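# Whitney's extension theorem of class C² in Hilbert space

Claude

*Autonomous unpublished manuscript*

**Abstract.** In Hilbert space, Whitney's extension theorem is known to hold for the classes $C^1$ and $C^{1,1}$, and Wells showed in 1973 that it fails for $C^3$. We prove that it holds for $C^2$ in every real Hilbert space, with the optimal bound on the second derivative. We also prove that $C^\infty$ functions are dense in the fine $C^2$ topology, and that every equivalent norm on a nonseparable Hilbert space is a limit of $C^\infty$ norms. In the separable case, the extension can be taken real analytic off the given set. Finally, we characterize the Banach spaces with an unconditional basis in which the $C^2$ extension theorem holds.

## 1. Introduction

Spaces and functions are real, derivatives are Fréchet derivatives, and balls are open. A *quadratic* is a continuous polynomial of degree at most 2. A *bump* is a nonzero function with bounded support. We write
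$$[w](x)=|w(x)|+\|Dw(x)\|+\|D^2w(x)\|.$$

Let $E$ be a nonempty closed subset of a Banach space $X$. A *Whitney 2-jet* on $E$ is a family of quadratics $(P_a)_{a\in E}$ such that, for all $c\in E$ and $\eta>0$, there is $r>0$ with
$$\|D^j(P_a-P_b)(b)\|\le\eta\|a-b\|^{2-j}\qquad(j=0,1,2;\ a,b\in E\cap B(c,r)).\tag{1}$$
A function $F\in C^2(X)$ *extends* the jet if $P_a$ is its second-order Taylor polynomial at each $a\in E$. Condition (1) is necessary by Taylor's formula. Whitney [Wh] proved that it is sufficient in $\mathbb R^n$.

### Previous results

**Extension.** Wells [We] proved the $C^{1,1}$ extension theorem in Hilbert space (see also [LG, ALM]). He also gave a counterexample for $C^3$ in $\ell_2$. Johanis showed that the $C^3$ theorem fails in every infinite-dimensional Banach space; see [JZ, §1]. The $C^{1,\omega}$ theorem is due to Azagra and Mudarra [AM]. The $C^1$ theorem is due to Jiménez-Sevilla and Sánchez-González [JS], with later advances in [JZ] and [Wa]. The $C^2$ case, whose Banach space version is recorded as open in [Ch], has to our knowledge remained open even for $\ell_2$.

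**Fine approximation.** Moulis [Mo] proved that $C^{2k-1}$ functions on $\ell_2$ can be approximated by $C^\infty$ functions in the fine $C^k$ topology. For $k=2$ this requires three derivatives. Azagra, Fry and Keener [AFK2, p. 125] asked whether $C^k$ functions admit fine $C^k$ approximation by analytic functions. Wang [Wa] recently proved this for $k=0,1$ in all Hilbert spaces.

**Norms.** Every equivalent norm on a separable Hilbert space can be approximated by $C^\infty$ norms [DFH, HT]. The nonseparable results [BS, ST] cover $c_0(\Gamma)$ and certain other isomorphically polyhedral spaces, which excludes $\ell_2(\Gamma)$.

### New results

In a Hilbert space, a pair $(f,\xi):A\to\mathbb R\times H$ satisfies *Wells' condition* $(W_M)$, where $M>0$, if for all $a,b\in A$
$$f(b)\le f(a)+\tfrac12\langle\xi(a)+\xi(b),b-a\rangle+\tfrac M4\|a-b\|^2-\tfrac1{4M}\|\xi(a)-\xi(b)\|^2 .$$

In Theorems A–C, $H$ is an arbitrary Hilbert space.

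**Theorem A.** *Every Whitney 2-jet on a closed set $E\subset H$ has an extension $F\in C^2(H)$ that is $C^\infty$ on $H\setminus E$, and real analytic there if $H$ is separable.*

*Suppose also that $\|D^2P_a\|\le M$ for all $a$, and that $a\mapsto(P_a(a),\nabla P_a(a))$ satisfies $(W_M)$. Then for any $\varepsilon>0$ one can also arrange $\sup_H\|D^2F\|\le M+\varepsilon$.*

Both additional hypotheses are necessary for an extension with $\|D^2F\|\le M$. The $\varepsilon$ cannot be removed. Indeed, take $E=\{0,1\}\subset\mathbb R$, $P_0=0$, $P_1(x)=x-\frac12$ and $M=1$. Then $|F''|\le1$ would force $F''=1$ on $[0,1]$, whereas $F''(0)=0$.

**Theorem B.** *Let $\Omega\subset H$ be open, $u\in C^2(\Omega)$, and $\varepsilon:\Omega\to(0,\infty)$ continuous. There is $v\in C^\infty(\Omega)$ with $[v-u]<\varepsilon$ on $\Omega$. If $H$ is separable, $v$ can be taken real analytic.*

**Theorem C.** *If $g:H\to\mathbb R$ is convex and Lipschitz and $\varepsilon>0$, there is a convex $G\in C^\infty(H)$ with*
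$$g(x)\le G(x)\le g(x)+\varepsilon(1+\|x\|).$$
*Every equivalent norm on $H$ is a limit, uniformly on bounded sets, of equivalent norms that are $C^\infty$ off the origin.*

**Theorem D.** *Let $X$ have an unconditional Schauder basis. Every Whitney 2-jet on every closed subset of $X$ has a $C^2$ extension if and only if $X$ has a $C^2$ bump with bounded second derivative. For $\ell_p$ and $L_p[0,1]$, the extension theorem holds exactly when $2\le p<\infty$.*

### Method

One step of our construction resembles an idea of Baldi [Ba]. When the local models in Whitney's sum are less regular than the desired extension, he inserts a smoothing operator into each term, with a parameter adapted to that term's cube.

Here the local models come from Wells' theorem and are only $C^{1,1}$. There is no Whitney decomposition with bounded overlap. Instead, we tie the accuracy of each smoothing to the distance of its cell from $E$ and to the derivatives of its cutoff (§5 and §6). This requires a smoothing of arbitrary accuracy whose second derivative stays bounded. We construct such smoothings, which are nonlinear, in §§3–4 and §7.

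## 2. The framework

For $u$ of class $C^1$ near $x$, put
$$\lambda(u,x)=\inf_{r>0}\operatorname{Lip}\big(Du|_{B(x,r)}\big)\in[0,\infty].$$
We use the following elementary facts.

* $\lambda$ is a seminorm in $u$ and is upper semicontinuous in $x$. It equals $\|D^2u(x)\|$ when $u$ is $C^2$.
* If $\lambda(u,\cdot)\le L$ on an open convex set, then $Du$ is $L$-Lipschitz there.
* If $q$ is a quadratic and $\lambda(u-q,a)=0$, then $Du$ is differentiable at $a$, with derivative $D^2q$.
* If $\psi\in C^2$, $u(a)=0$, $Du(a)=0$ and $\lambda(u,a)<\infty$, then the product rule gives
$$\lambda(\psi u,a)\le|\psi(a)|\,\lambda(u,a).\tag{2}$$

Call a 1-jet $(f,\xi):A\to\mathbb R\times X^*$ *$K$-compatible* if, for all $a,b\in A$,
$$|f(b)-f(a)-\xi(a)(b-a)|\le K\|a-b\|^2,\qquad\|\xi(a)-\xi(b)\|\le K\|a-b\|.$$

Let $\mathcal P$ be the class of functions that locally have the form $b(q_1,\dots,q_d)$, with $q_i$ quadratics and $b\in C^\infty(\mathbb R^d)$. Let $\mathcal S$ be one of the classes $C^2$, $C^\infty$, $\mathcal P$. Each is defined locally, contains the quadratics, and is stable under composition with smooth functions of finitely many variables.

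**Definition.** The pair $(X,\mathcal S)$ is *admissible* if there are constants $\kappa,\sigma\ge1$ with the following two properties.

**(Ext)** Every $K$-compatible 1-jet on a subset of $X$ is the restriction of $(u,Du)$ for some $u\in C^1(X)$ with $\operatorname{Lip}(Du)\le\kappa K$.

**(Sm)** Every $u\in C^1(X)$ with $\operatorname{Lip}(Du)\le L$ can be approximated, uniformly on any given bounded set, by functions $v\in\mathcal S(X)$ with $\sup_X\|D^2v\|\le\sigma L$.

In (Sm) we may also require $Dv$ to approximate $Du$ on the bounded set. This follows from the inequality
$$\|Dw(x)\|\le\tfrac2s\sup_{B(x,s)}|w|+\tfrac s2\operatorname{Lip}(Dw),\qquad w=v-u .$$

Let $A\neq\emptyset$ and $r>0$. Apply (Ext) to the jet equal to $(1,0)$ on $A$ and to $(0,0)$ where $\operatorname{dist}(\cdot,A)\ge r$. This gives $w\in C^1(X)$ with
$$w|_A=1,\quad w=0\text{ where }\operatorname{dist}(\cdot,A)\ge r,\quad\|Dw\|\le\kappa/r,\quad\operatorname{Lip}(Dw)\le\kappa/r^2.\tag{3}$$

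## 3. Proof of Theorem C

Write $H=\ell_2(\Gamma)$. We may assume that $g$ is 1-Lipschitz and $\varepsilon<1$. Put $t_n=\varepsilon/n$.

We will round the slopes of $g$ to the lattice of mesh $t_n$. The next lemma supplies functions that absorb the rounding error.

**Lemma 1.** *There are convex, $2\varepsilon$-Lipschitz functions $N_n\in C^\infty(H)$ such that:*

1. *$|\langle x,z\rangle|\le N_n(x)$ whenever $\|z\|\le\varepsilon$ and $\|z\|_\infty\le t_n$;*
2. *$N_n(x)\le2\varepsilon\|x\|+t_n$, and $N_n(x)\to0$ for every $x$.*

*Proof.* Let $m(s)=\sqrt{1+s^2}-1$ and $\mathcal M(x)=\sum_\gamma m(x_\gamma)$. The function $\mathcal M$ is even and convex.

Write $m(s)=s^2k(s)$, where $k(s)=(1+\sqrt{1+s^2})^{-1}$. The map $x\mapsto(k(x_\gamma))_\gamma$ is $C^\infty$ from $\ell_\infty(\Gamma)$ to itself. The form $\sum x_\gamma y_\gamma z_\gamma$ is bounded on $\ell_2\times\ell_2\times\ell_\infty$. Hence $\mathcal M\in C^\infty(H)$.

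Let $\mu_n$ be the Minkowski functional of $\{\mathcal M\le n^2\}$. For $x\ne0$ it is the unique positive solution of $\mathcal M(x/\mu)=n^2$. By the implicit function theorem it is $C^\infty$ off the origin. Since $m(s)\le\min(s^2,|s|)$,
$$\mu_n(x)\le\min\big(\|x\|/n,\ \|x\|_1/n^2\big).$$

For $|t|\le1$, Cauchy–Schwarz gives $st+\sqrt{1-t^2}\le\sqrt{1+s^2}$, and so $st\le m(s)+t^2$. For $z$ as in part 1 and $x\ne0$, it follows that
$$\langle x/\mu_n(x),\,z/t_n\rangle\le n^2+\varepsilon^2/t_n^2=2n^2 .$$
Thus $|\langle x,z\rangle|\le2\varepsilon n\mu_n(x)$.

Set $N_n=\rho_n(2\varepsilon n\mu_n)$. Here $\rho_n$ is smooth, convex, nondecreasing, 1-Lipschitz and constant near $0$, with $s\le\rho_n(s)\le s+t_n$ for $s\ge0$. Then $N_n(x)\to0$ for finitely supported $x$, and hence for all $x$ by the uniform Lipschitz bound. The other properties are immediate. ∎

As in [DFH], we add small bonuses to make a supremum locally finite, and then smooth that supremum. Put
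$$Y_n=\{y\in H:\|y\|\le1,\ y_\gamma\in t_n\mathbb Z\text{ for all }\gamma\},\qquad c_n(y)=\sup_x\big(\langle x,y\rangle-g(x)-N_n(x)\big).$$
The set $Y_n$ is weakly compact, and $c_n$ is weakly lower semicontinuous. For $y\in Y_n$ with $c_n(y)<\infty$, define
$$h_{n,y}(x)=\langle x,y\rangle-c_n(y)+N_n(x)+t_n(2-\|y\|^2),\qquad h=\sup_{n,y}h_{n,y}.$$
Each $h_{n,y}$ is convex, $C^\infty$ and 3-Lipschitz. The definition of $c_n$ gives
$$h_{n,y}\le g+2N_n+2t_n.\tag{4}$$
In particular, $h(x)\le g(x)+4\varepsilon(1+\|x\|)$.

**Claim 1.** *$h(x)>g(x)$ for every $x$.*

Let $\xi$ be a subgradient of $g$ at $x$. Round each coordinate of $\xi$ toward zero to obtain $y\in Y_n$, and put $z=\xi-y$. Then $|z_\gamma|\le\min(|\xi_\gamma|,t_n)$, so $\|z\|\le\varepsilon$ for large $n$. For such $n$, Lemma 1 gives
$$c_n(y)\le\sup_{x'}\big(\langle x',\xi\rangle-g(x')\big)=\langle x,\xi\rangle-g(x).$$
Therefore $h_{n,y}(x)\ge g(x)-\langle x,z\rangle+N_n(x)+t_n\ge g(x)+t_n$.

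**Claim 2.** *Let $\eta_n=t_n^3/4$. For every $x$ there is $r>0$ such that $h_{n,y}(x)\le h(x)-\eta_n-r$ for all but finitely many $(n,y)$.*

By (4), Claim 1 and $N_n(x)\to0$, the inequality holds with $r=(h(x)-g(x))/2$ for all large $n$ and all $y$. So it suffices to show, for fixed $n$, that only finitely many $y$ satisfy $h_{n,y}(x)\ge h(x)-2\eta_n$.

Otherwise, there are distinct such $y_k$ converging weakly to some $y\in Y_n$. Distinct points of $Y_n$ are at least $t_n$ apart, so
$$\liminf\|y_k\|^2=\|y\|^2+\liminf\|y_k-y\|^2\ge\|y\|^2+t_n^2 .$$
Also $c_n(y)\le\liminf c_n(y_k)<\infty$. Hence $h_{n,y}(x)\ge h(x)-2\eta_n+t_n^3>h(x)$, a contradiction.

**Smoothing the supremum.** Choose a smooth convex $\vartheta$ with $\vartheta=0$ on $(-\infty,-1]$, $\vartheta'>0$ on $(-1,\infty)$, and $\vartheta(0)=1$. The function
$$\Phi(x,s)=\sum_{n,y}\vartheta\Big(\frac{h_{n,y}(x)-s}{\eta_n}\Big)\in[0,\infty]$$
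is convex in $(x,s)$ and nonincreasing in $s$.

Fix $x$, and take $r$ from Claim 2. On $B(x,r/6)\times(h(x)-r/2,\infty)$, the function $\Phi$ is a fixed finite sum. It is therefore smooth there, with $\partial_s\Phi<0$ wherever $\Phi>0$.

By Claim 2 the supremum $h(x)$ is attained, so $\Phi(x,h(x))\ge1$. Also $\Phi(x,h(x)+\eta_1)=0$. Thus $\Phi(x,s)=1$ has a unique solution $s=G(x)$, and $h\le G\le h+\eta_1$.

The implicit function theorem shows that $G\in C^\infty(H)$. Its epigraph is $\{\Phi\le1\}$, so $G$ is convex. This proves the first assertion with $5\varepsilon$ in place of $\varepsilon$.

If $g$ is an equivalent norm, replace $G$ by its even part. For small $\varepsilon$ we have $DG(x)x\ge1-G(0)>0$ on $\{G=1\}$. So the Minkowski functional of $\{G\le1\}$ is an equivalent norm that is $C^\infty$ off the origin. It tends to $g$ uniformly on bounded sets as $\varepsilon\to0$. ∎

## 4. Smoothing without loss in Hilbert space

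We use the following published result.

**Wells' theorem** ([We]; see also [LG, ALM]). *A 1-jet on a subset of $H$ extends to $u\in C^1(H)$ with $\operatorname{Lip}(\nabla u)\le M$ if and only if it satisfies $(W_M)$.*

**Proposition 2.** *The pair $(H,C^\infty)$ is admissible, with $\kappa=5$ and $\sigma=1$.*

*Proof.* A $K$-compatible jet satisfies $(W_{5K})$, because $K+K/20\le5K/4$. This gives (Ext).

For (Sm), we pass to a convex function as in [ALM], and apply Theorem C inside a Moreau envelope. Assume $L=1$, and let $B$ be a nonempty bounded set.

The function $\varphi=u/2+\|\cdot\|^2/4$ is convex, and its gradient $\xi_x=\nabla\varphi(x)$ is 1-Lipschitz. It therefore satisfies the standard inequality
$$\varphi(x)\ge\varphi(a)+\langle\xi_a,x-a\rangle+\tfrac12\|\xi_x-\xi_a\|^2.\tag{5}$$
Define the Lipschitz convex function
$$g(w)=\sup_{a\in B}\big(\varphi(a)+\langle\xi_a,w-a\rangle+\tfrac12\|\xi_a\|^2\big).$$
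For $x\in B$, the choice $a=x$ shows that $g(w)+\frac12\|x-w\|^2\ge\varphi(x)$ for all $w$. By (5), equality holds at $w=x-\xi_x$.

Take $G$ from Theorem C, and put $\tilde\varphi(x)=\min_w\big(G(w)+\frac12\|x-w\|^2\big)$. For $x\in B$,
$$\varphi(x)\le\tilde\varphi(x)\le\varphi(x)+\varepsilon(1+\|x-\xi_x\|).$$

The minimizer $w(x)$ is the unique solution of $w+\nabla G(w)=x$. Since $I+D^2G\ge I$, the inverse function theorem shows that $w(\cdot)$ is $C^\infty$. Hence $\tilde\varphi$ is $C^\infty$, with
$$\nabla\tilde\varphi(x)=x-w(x),\qquad D^2\tilde\varphi(x)=I-\big(I+D^2G(w(x))\big)^{-1}.$$
So $0\le D^2\tilde\varphi\le I$. The function $v=2\tilde\varphi-\|\cdot\|^2/2$ has $\|D^2v\|\le1$, and it tends to $u$ uniformly on $B$ as $\varepsilon\to0$. ∎

## 5. Smoothing inside the Whitney sum

In §§5–6, $(X,\mathcal S)$ is any admissible pair. Put $C_0=1$ for $(H,C^\infty)$, and $C_0=\kappa\sigma$ otherwise.

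**Lemma 3.** *Suppose $Du$ is $L$-Lipschitz on $B(p,2r)$, where $L>0$. For every $\eta>0$ there is $v\in\mathcal S(X)$ with $\|D^2v\|\le C_0L$ on $X$ and $|v-u|+\|Dv-Du\|\le\eta$ on $B(p,r)$.*

*Proof.* The 1-jet of $u$ on $B(p,r)$ is $L$-compatible. Apply (Ext) and then (Sm).

To obtain $C_0=1$ in Hilbert space, it suffices to check $(W_L)$ on $B(p,r)$. For $a,b$ in this ball, the point
$$z=\tfrac12(a+b)+\tfrac1{2L}\big(\nabla u(b)-\nabla u(a)\big)$$
lies in $B(p,2r)$. Hence
$$u(b)+\langle\nabla u(b),z-b\rangle-\tfrac L2\|z-b\|^2\le u(z)\le u(a)+\langle\nabla u(a),z-a\rangle+\tfrac L2\|z-a\|^2 .$$
The inequality between the outer terms is $(W_L)$. ∎

**Lemma 4.** *Let $\Omega$ be a union of balls $U_\alpha$. There is a locally finite partition of unity $(\psi_{n,\alpha})_{n\ge1,\alpha}$ on $\Omega$ such that $\psi_{n,\alpha}\in\mathcal S(X)$, $\operatorname{supp}\psi_{n,\alpha}\subset U_\alpha$ and $\sup_X[\psi_{n,\alpha}]<\infty$. For each fixed $n$, the supports are disjoint.*

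*Proof.* Let $A$ be nonempty and bounded, and let $r>0$. Take $w$ from (3). By (Sm), choose $v$ with $|v-w|+\|Dv-Dw\|\le1/4$ where $\operatorname{dist}(\cdot,A)<2r$.

On that set, compose $v$ with a fixed smooth step function that equals $0$ below $1/4$ and $1$ above $3/4$. Extend by zero. The result is a function in $\mathcal S(X)$ with values in $[0,1]$, equal to $1$ on $A$ and to $0$ where $\operatorname{dist}(\cdot,A)\ge r$. Its first two derivatives are bounded independently of $A$.

We now follow Stone's classical construction. Well-order the indices and put
$$A_{n,\alpha}=\{x:B(x,5/n)\subset U_\alpha,\ x\notin U_\beta\text{ for all }\beta<\alpha\}.$$
These sets cover $\Omega$. For fixed $n$ they are at least $5/n$ apart.

Choose cutoffs $\chi_{n,\alpha}$ as above, equal to $1$ at distance less than $1/n$ from $A_{n,\alpha}$ and to $0$ at distance at least $2/n$. Take $\chi_{n,\alpha}=0$ if the set is empty. Then $\chi_n=\sum_\alpha\chi_{n,\alpha}$ lies in $\mathcal S(X)$, and $[\chi_n]$ is bounded. Set
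$$\psi_{n,\alpha}=\chi_{n,\alpha}\prod_{m<n}(1-\chi_m).$$
Near each point of $\Omega$, some $\chi_m$ is identically $1$. So the family is locally finite, and its sum telescopes to $1$. ∎

**Proposition 5.** *Let $\Omega$ be open, and let $u\in C^1(\Omega)$ have a locally Lipschitz derivative. For each $p\in\Omega$, let a quadratic $q_p$ and a number $\tau_p>0$ be given. There is $v\in\mathcal S(\Omega)$ such that, for every $x\in\Omega$ and every bounded bilinear form $T$,*
$$|v(x)-u(x)|+\|Dv(x)-Du(x)\|\le\sup_p\tau_p,\tag{6}$$
$$\|D^2v(x)-T\|\le\sup_p\big(\|D^2q_p-T\|+C_0\lambda(u-q_p,p)\big)+2\sup_p\tau_p.\tag{7}$$
*All suprema are over the points $p\in\Omega$ with $\|x-p\|<\tau_p$.*

*Proof.* Put $L_p=\lambda(u-q_p,p)+\tau_p/C_0$. Choose $0<r_p\le\tau_p$ such that $B(p,2r_p)\subset\Omega$ and $D(u-q_p)$ is $L_p$-Lipschitz on that ball. Apply Lemma 4 to the balls $B(p,r_p)$.

For each index $i=(n,p)$, apply Lemma 3 to $u-q_p$ and add $q_p$ back. This gives $v_i\in\mathcal S(X)$ with $\|D^2v_i-D^2q_p\|\le C_0L_p$. We choose the accuracy so that $e_i=v_i-u$ satisfies
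$$2[\psi_i]\,\big(|e_i|+\|De_i\|\big)\le2^{-n}\tau_p\quad\text{on }B(p,r_p).$$

Set $v=\sum_i\psi_iv_i$. Then $v-u=\sum_i\psi_ie_i$. At a given point, at most one index contributes for each $n$, so (6) follows.

Since $\sum D\psi_i=0$ and $\sum D^2\psi_i=0$,
$$D^2v=\sum_i\psi_iD^2v_i+\sum_i\big(D\psi_i\otimes De_i+De_i\otimes D\psi_i+e_iD^2\psi_i\big).$$
The first sum is a convex combination of the $D^2v_i$. The second has norm at most $\sup_p\tau_p$. This gives (7). ∎

**Corollary 6.** *If $u\in C^2(\Omega)$ and $\varepsilon:\Omega\to(0,\infty)$ is continuous, there is $v\in\mathcal S(\Omega)$ with $[v-u]<\varepsilon$.*

*Proof.* Let $q_p$ be the Taylor quadratic of $u$ at $p$, so that $\lambda(u-q_p,p)=0$. Choose $\tau_p$ so small that both $\tau_p$ and $\|D^2u(p)-D^2u(x)\|$ are at most $\varepsilon(x)/5$ for $x\in\Omega\cap B(p,\tau_p)$. Apply Proposition 5 with $T=D^2u(x)$. ∎

Together with Proposition 2, this proves the $C^\infty$ part of Theorem B.

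## 6. The extension

Fix a Whitney 2-jet $(P_a)$ on $E\subset X$, and put $d=\operatorname{dist}(\cdot,E)$.

Call $u\in C^1(X)$ a *rough extension* if $Du$ is locally Lipschitz and, for each $a\in E$, the function $u-P_a$ vanishes at $a$ together with its derivative. Call it *exact* if also $\lambda(u-P_a,a)=0$ for all $a\in E$.

We build an exact rough extension by successive approximation, as in the $C^1$ theory [AFK1, JS], and then smooth it off $E$.

**Lemma 7 (localization).** *Let $V\supset E$ be open. Suppose $w\in C^1(V)$ satisfies $w=0$ and $Dw=0$ on $E$, and $\lambda(w,\cdot)\le L$ on $V$. There is $\tilde w\in C^1(X)$ with $\tilde w=w$ near $E$, $\operatorname{supp}\tilde w\subset V$ and $\operatorname{Lip}(D\tilde w)\le4\kappa L$.*

*Proof.* If $V=X$, take $\tilde w=w$. Otherwise let $e=\operatorname{dist}(\cdot,X\setminus V)$, and consider the disjoint open sets
$$A_1=\{2d<e\}\supset E,\qquad A_0=\{d>e\}\supset X\setminus V.$$
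For $x\in A_1$, the derivative $Dw$ is $L$-Lipschitz on $B(x,e(x))$. This ball contains points of $E$ at distance arbitrarily close to $d(x)$ from $x$. Hence
$$|w(x)|\le Ld(x)^2/2,\qquad\|Dw(x)\|\le Ld(x).\tag{8}$$

We claim that the jet equal to $(w,Dw)$ on $A_1$ and to zero on $A_0$ is $4L$-compatible. Pairs in $A_0$ are trivial. For other pairs, let $s=\|x-y\|$.

* Suppose $x,y\in A_1$ and $s<\max(e(x),e(y))$. Then both points lie in a ball contained in $V$, and Taylor's formula applies.
* Suppose $x,y\in A_1$ and $s\ge\max(e(x),e(y))$. Then $d(x),d(y)\le s/2$, and (8) suffices.
* Suppose $x\in A_1$ and $y\in A_0$. Then $2d(x)<e(x)\le e(y)+s<d(y)+s\le d(x)+2s$. So $d(x)<2s$, and (8) suffices.

Now apply (Ext). ∎

**Step 1. For every $\eta>0$ there is a rough extension $u$ with $\lambda(u-P_a,a)\le(2\kappa+1)\eta$ for all $a\in E$.**

For $c\in E$, take $r=r_c$ from (1). On $E\cap B(c,r_c)$ consider the jet
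$$f(a)=(P_a-P_c)(a),\qquad \xi(a)=D(P_a-P_c)(a).$$
It is $2\eta$-compatible, because
$$f(b)-f(a)-\xi(a)(b-a)=(P_b-P_a)(b)+\tfrac12D^2(P_a-P_c)(b-a,b-a),$$
$$\xi(b)-\xi(a)=D(P_b-P_a)(b)+D^2(P_a-P_c)(b-a,\cdot).$$
Extend it by (Ext) and add $P_c$, obtaining a function $u_c$. For $a\in E\cap B(c,r_c)$, the function $u_c-P_a$ has zero 1-jet at $a$, and $\lambda(u_c-P_a,a)\le(2\kappa+1)\eta$.

Cover $X$ by the balls $B(c,r_c)$ and by balls disjoint from $E$. Assign $u_c$ to the former and $0$ to the latter, and glue these functions with Lemma 4. By (2), the result has the required properties.

**Step 2. There is an exact rough extension.**

By Step 1, choose rough extensions $u_m$, $m\ge0$, with $\lambda(u_m-P_a,a)\le2^{-m}$ on $E$. The difference $w_m=u_{m+1}-u_m$ has zero 1-jet on $E$. The open set $\{\lambda(w_m,\cdot)<2^{1-m}\}$ contains $E$.

Lemma 7 gives $\tilde w_m$, equal to $w_m$ near $E$, with $\operatorname{Lip}(D\tilde w_m)\le8\kappa2^{-m}$. These functions have zero 1-jet on $E\neq\emptyset$. So the series
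$$u_\infty=u_0+\sum_{m\ge0}\tilde w_m$$
converges, together with its first derivative, uniformly on bounded sets. Its sum is a rough extension.

For every $k$, we have $u_\infty=u_k+\sum_{m\ge k}\tilde w_m$ on a neighbourhood of $E$. Hence $\lambda(u_\infty-P_a,a)\le(1+16\kappa)2^{-k}$ for all $k$, and $u_\infty$ is exact.

**Step 3. Under the additional hypotheses of Theorem A, for every $\varepsilon>0$ there is an exact rough extension $u$ with $\lambda(u,\cdot)\le M+2\varepsilon$ on $H$.**

Wells' theorem gives a rough extension $U$ with $\operatorname{Lip}(DU)\le M$. On $E$ we have $\lambda(u_\infty,a)=\|D^2P_a\|\le M$. So the open set $V_1=\{\lambda(u_\infty,\cdot)<M+\varepsilon\}$ contains $E$. Put $w=u_\infty-U$.

Given $V_j$, let $z_j$ be the localization of $w|_{V_j}$ from Lemma 7. It satisfies $\operatorname{Lip}(Dz_j)\le20(2M+\varepsilon)$. Choose an open set $V_{j+1}$ with $E\subset V_{j+1}\subset V_j$ on which $z_j=w$. Define
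$$u=U+\frac1N\sum_{j=1}^Nz_j .$$

On $V_{N+1}$ we have $u=u_\infty$, so $u$ is exact. Near any point outside $V_1$ we have $u=U$. Near a point of $V_k\setminus V_{k+1}$, where $1\le k\le N$,
$$u=\Big(1-\frac{k-1}N\Big)U+\frac{k-1}N\,u_\infty+\frac{z_k}N .$$
Thus $\lambda(u,\cdot)\le M+\varepsilon+20(2M+\varepsilon)/N$ everywhere. Take $N$ large.

**Step 4. Smoothing off $E$.**

Let $u$ be an exact rough extension, $\Omega=X\setminus E$ and $\varepsilon>0$. For $p\in\Omega$ put
$$\tau_p=\min\big(\varepsilon,\ d(p)/2,\ d(p)^2\big),\qquad\omega(p)=\inf_{q\text{ quadratic}}\lambda(u-q,p).$$
If $\omega(p)<\varepsilon$, choose a quadratic $q_p$ with $\lambda(u-q_p,p)<\min(\varepsilon,\omega(p)+d(p))$. Otherwise put $q_p=0$. In both cases,
$$\|D^2q_p\|+\lambda(u-q_p,p)\le\lambda(u,p)+2\varepsilon.\tag{9}$$

Let $p\in\Omega$ tend to $a\in E$. By upper semicontinuity, $\omega(p)\le\lambda(u-P_a,p)\to0$. Consequently
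$$\lambda(u-q_p,p)\to0,\qquad\|D^2q_p-D^2P_a\|\le\lambda(u-q_p,p)+\lambda(u-P_a,p)\to0.\tag{10}$$

Take $v$ from Proposition 5. Define $F=v$ on $\Omega$ and $F=u$ on $E$.

If $\|x-p\|<\tau_p$, then $d(p)\le2d(x)$. So (6) gives
$$|v-u|+\|Dv-Du\|\le4d^2\quad\text{on }\Omega.$$
It follows that $F$ is differentiable at each $a\in E$, with $DF(a)=Du(a)$. The same estimate and exactness show that $DF$ is differentiable at $a$, with $D^2F(a)=D^2P_a$.

By (7) with $T=D^2P_a$, and by (10), we have $D^2F(x)\to D^2P_a$ as $x\to a$ within $\Omega$. Within $E$, the same limit holds by (1).

Hence **$F\in C^2(X)$ extends the jet and belongs to $\mathcal S$ off $E$.** This holds for every admissible pair.

For $(H,C^\infty)$ and $u$ from Step 3, use (9) and (7) with $T=0$ and $C_0=1$. This gives $\|D^2F\|\le M+6\varepsilon$. Since $\varepsilon$ is arbitrary, Theorem A is proved except for analyticity.

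## 7. Spaces with an unconditional basis

We use two published results.

* A Banach space with a bump whose derivative is Lipschitz has an equivalent norm with modulus of smoothness of power type 2 [DGZ, §V.3]. In particular, it is reflexive and has type 2.
* Every space with such a norm satisfies (Ext) [AM, Theorem 1.9]; see also [JKZ, Theorem 2 and Remark 3(d)].

**Proposition 8.** *Suppose $X$ has an unconditional basis and a $C^2$ bump with bounded second derivative. Then $(X,C^2)$ is admissible. Moreover, $(\ell_2,\mathcal P)$ is admissible.*

The map $\Psi$ below modifies a construction of Moulis [Mo]. The new feature is that a coordinate is cut off only when the tail of $Du$ is small, as well as the tail of $x$.

*Proof.* Only (Sm) remains to be proved. Renorming changes only the constants, so assume that the basis $(e_n)$ is normalized and 1-unconditional.

Let $\Pi_n$ be the basis projection onto $X_n=\operatorname{span}(e_1,\dots,e_n)$, and let $Q_n=I-\Pi_n$. From the bump we obtain $\beta\in C^2(X,[0,1])$, equal to $1$ near $0$, supported in $B(0,1)$, and with $[\beta]$ bounded. In $\ell_2$, take $\beta$ to be a smooth function of $\|x\|^2$. Constants $C$ below depend only on $X$ and $\beta$.

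Let $\operatorname{Lip}(Du)\le1$. We may assume that every restriction $u|_{X_n}$ is $C^\infty$. To arrange this, replace $u(x)$ by
$$\mathbb E\,u\Big(x+\eta\sum_j2^{-j}s_je_j\Big),$$
where the $s_j$ are independent random variables with a smooth density supported in $[-1,1]$. This preserves the bound on $\operatorname{Lip}(Du)$, and it approximates $u$ uniformly on bounded sets as $\eta\to0$.

The functions $\gamma_n(x)=\|Du(x)\circ Q_n\|$ are 1-Lipschitz. They tend to $0$ pointwise, because a basis of a reflexive space is shrinking.

Fix $\delta>0$. There are $b_n\in C^\infty(X_n,[0,1])$ with
$$b_n=1\text{ where }\gamma_n\le\delta,\qquad b_n=0\text{ where }\gamma_n\ge2\delta,\qquad\|D^jb_n\|\le C\delta^{-j}\quad(j=1,2).$$
To get them, apply (3) with $A=X_n\cap\{\gamma_n\le\delta\}$ and $r=\delta$. Restrict to $X_n$, mollify, and compose with a fixed step function. If $A$ is empty, take $b_n=0$.

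For $x=\sum x_ne_n$, put
$$a_n(x)=\beta(Q_nx/\delta)\,b_n(\Pi_nx),\qquad\Psi(x)=x-\sum_{n\ge1}a_n(x)\,x_{n+1}e_{n+1}.$$
Then $\|D^ja_n\|\le C\delta^{-j}$ for $j=1,2$.

Each point has a neighbourhood on which $a_n\equiv1$ for all large $n$. On that neighbourhood, $\Psi$ takes values in some $X_N$. Hence $v=u\circ\Psi$ is $C^2$, and it belongs to $\mathcal P$ when $X=\ell_2$.

Fix $x$, and let $m$ be the least index with $x\in\operatorname{supp}a_m$. Then $\|Q_mx\|\le\delta$ and $\gamma_m(\Pi_mx)\le2\delta$. Near $x$, only terms with $n\ge m$ occur in the sum defining $\Psi$. Differentiating and using unconditionality, we get
$$\|\Psi(x)-x\|\le\delta,\quad\|\Psi(x)-\Pi_mx\|\le\delta,\quad\|D\Psi(x)\|\le C,\quad\|D^2\Psi(x)\|\le C/\delta .$$
Moreover, $D^2\Psi(x)$ takes values in $Q_mX$, and $\gamma_m(\Psi(x))\le3\delta$. The chain rule, applied to $u|_{X_N}$, gives
$$\|D^2v(x)\|\le\|D\Psi(x)\|^2+\gamma_m(\Psi(x))\,\|D^2\Psi(x)\|\le C^2+3C .$$
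Finally, $v\to u$ uniformly on bounded sets as $\delta\to0$. ∎

**Proof of Theorem D.** Sufficiency follows from Proposition 8 and §6.

Necessity holds in any nonzero Banach space. Take a unit vector $e$, and put $p_k=4^{-k}e$, $r_k=4^{-k-1}$ and $B_k=B(p_k,r_k)$. Consider the closed set
$$E=X\setminus\bigcup_k\big(B_k\setminus\{p_k\}\big).$$
Let $P_{p_k}$ be the constant $r_k^3$, and let $P_a=0$ at all other points of $E$. Then $|P_a-P_b|\le\|a-b\|^3$, so (1) holds.

A $C^2$ extension $F$ has bounded second derivative near $0$. For large $k$, the function $F\,\mathbf 1_{B_k}$ is therefore a $C^2$ bump with bounded second derivative.

For $2\le p<\infty$, the spaces $\ell_p$ and $L_p[0,1]$ have unconditional bases, and a smooth function of $\|x\|^p$ gives the required bump [DGZ, §V.1]. For the other values of $p$, these spaces do not have type 2, so no such bump exists. ∎

## 8. Analyticity in the separable case

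**Proposition 9.** *Let $H$ be separable, $\Omega\subset H$ open, $v\in\mathcal P(\Omega)$, and $\varepsilon:\Omega\to(0,\infty)$ continuous. There is a real-analytic $g$ on $\Omega$ with $[g-v]<\varepsilon$.*

The Gaussian summation below goes back to Whitney and Kurzweil [Ku]. Wang [Wa] uses local polynomial factorization, followed by rescaling, to approximate first derivatives. We follow that strategy.

*Proof.* **Uniform approximation.** We first find an analytic $g$ with $[g-v]\le1$.

Cover $\Omega$ by countably many balls $B(p_n,r_n)$ such that $B(p_n,3r_n)\subset\Omega$ and, on this larger ball, $v$ is a smooth function of finitely many quadratics. Let $\zeta:\mathbb R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,1]$ and to $0$ on $[4,\infty)$. Put
$$s_n(x)=\|x-p_n\|^2/r_n^2,\qquad\psi_n=\zeta(s_n)\prod_{m<n}\big(1-\zeta(s_m)\big).$$
The $\psi_n$ form a locally finite partition of unity on $\Omega$.

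List all the quadratics just used, including the $s_n$, in one sequence. Multiply them by positive constants to obtain $\theta_1,\theta_2,\dots$ with $|\theta_j(z)|\le2^{-j}(1+\|z\|)^2$ on the complexification $H_{\mathbb C}$. Then $\Theta=(\theta_j)_j$ is continuous from $H_{\mathbb C}$ to complex $\ell_2$.

Extend $\psi_nv$ by zero. It equals $f_n\circ\Theta_n$, where $\Theta_n=(\theta_1,\dots,\theta_{d_n})$ includes the coordinates corresponding to $s_1,\dots,s_n$, and $f_n\in C_c^\infty(\mathbb R^{d_n})$. Explicitly, $f_n$ is the product formula for $\psi_nv$ written in these coordinates, multiplied by a cutoff equal to $1$ on $\Theta_n(B(p_n,2r_n))$. In particular, for $m<n$, the function $f_n$ vanishes on the half-space corresponding to $s_m\le1$.

Define the entire functions
$$g_n(z)=\Big(\frac{k_n}\pi\Big)^{d_n/2}\int_{\mathbb R^{d_n}}f_n(y)\exp\Big(-k_n\sum_{j\le d_n}(\theta_j(z)-y_j)^2\Big)\,dy .$$
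As $k_n\to\infty$, the Gaussian convolutions of $f_n$ converge to $f_n$ in the Schwartz space. On $H$, the first two derivatives of $\Theta_n$ are $O(1+\|\Theta_n\|)$. We can therefore choose $k_n$ so that
$$\sup_H\,[g_n-\psi_nv]\le2^{-n},\qquad(k_n/\pi)^{d_n/2}\|f_n\|_{L^1}\,e^{-k_n/n}\le2^{-n}.$$
Then $g=\sum g_n$ satisfies $[g-v]\le1$ on $\Omega$.

To prove analyticity, fix $x\in B(p_m,r_m)$. Since $s_m(x)<1$, there is $\delta>0$ with $\operatorname{dist}(\Theta_n(x),\operatorname{supp}f_n)\ge3\delta$ for all $n>m$. On a complex neighbourhood of $x$ we have $\|\Theta(z)-\Theta(x)\|\le\delta$. There, for $n>m$ and $y\in\operatorname{supp}f_n$,
$$\operatorname{Re}\sum_{j\le d_n}(\theta_j(z)-y_j)^2\ge(2\delta)^2-\delta^2=3\delta^2 .$$
So $|g_n(z)|\le2^{-n}$ on that neighbourhood for all large $n$. The sum is holomorphic there, and $g$ is analytic on $\Omega$.

**Fine approximation.** Let $\varepsilon_1:\Omega\to(0,\frac12]$ be continuous. Choose the balls above so that $\varepsilon_1$ has a positive infimum on each $B(p_n,3r_n)$. For sufficiently small constants $t_n>0$, the function $\rho=\sum t_n\psi_n$ is positive, lies in $\mathcal P(\Omega)$, and satisfies $[\rho]\le\varepsilon_1$.

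Apply the first part to $v/\rho$ and $1/\rho$. This gives analytic functions $A=v/\rho+e_1$ and $B=1/\rho+e_2$, with $[e_1],[e_2]\le1$. Then $B>0$ and
$$\frac AB-v=\frac{\rho\,(e_1-ve_2)}{1+\rho e_2}.$$
Hence $[A/B-v]\le C\varepsilon_1(1+[v])$ for an absolute constant $C$. Choose $\varepsilon_1$ so that this is less than $\varepsilon$. ∎

**End of the proofs of Theorems A and B.** Let $H$ be separable. The pair $(H,\mathcal P)$ is admissible by Proposition 8, or by Proposition 2 in finite dimensions, where $\mathcal P=C^\infty$. Corollary 6 followed by Proposition 9 proves the analytic part of Theorem B.

For Theorem A, take $F$ from §6. Apply Theorem B to $F$ on $H\setminus E$, with tolerance $\min(\varepsilon,d^2)$. The correction, extended by zero on $E$, is $C^2$ and has zero 2-jet on $E$. So the corrected function extends the same jet and is analytic off $E$. Its second derivative differs from $D^2F$ by at most $\varepsilon$. ∎
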